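# HYPERBOLIC 3-MANIFOLDS WITH INTEGRAL TRACES IN A PRESCRIBED FIELD

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Jeon proved that only finitely many hyperbolic 3-manifolds have bounded volume and trace field degree. We let the volume grow and fix the arithmetic instead. We show that a large class of cocompact $S$-arithmetic lattices in products $\mathrm{SL}_2(\mathbb C)\times G'$ contain cocompact lattices of the first factor, in infinitely many commensurability classes. For example, every non-real number field of degree at least 8 that is closed under complex conjugation is the invariant trace field of closed hyperbolic 3-manifolds whose traces are algebraic integers and whose systoles are arbitrarily small. The primes in the denominators can also be prescribed, as Neumann suggested. The proof glues hyperideal tetrahedra and uses a spectral gap.

## 1. Introduction

The invariant trace field, the invariant quaternion algebra and the set of *denominators* (the primes at which some trace is not integral) are the basic arithmetic invariants of a hyperbolic 3-manifold. Jeon [9], [10] showed that bounding the volume and the degree of the field leaves finitely many manifolds. When the volume is free, one wants to know which arithmetic data occur.

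**Question 1.** Given a non-real number field $K\subset\mathbb C$ and a finite set $S$ of its primes, is there a hyperbolic 3-manifold with invariant trace field $K$ and set of denominators $S$? In particular, can all the traces be algebraic integers?

Neumann [14] conjectured that every field and quaternion algebra occur, and proposed Question 1 as a stronger form of the conjecture. Arithmetic manifolds give the fields with one complex place, and the one further general result recorded in [14] concerns multiquadratic fields. See [8] for experiments. The manifolds with short geodesics of Agol [1] and Belolipetsky–Thomson [3] have a fixed trace field, but are obtained by allowing denominators. To control the denominators, Neumann suggested searching inside a higher rank arithmetic group.

**Question 2.** Let $\Lambda$ be an irreducible lattice in $\mathrm{SL}_2(\mathbb C)\times G'$, with $G'$ noncompact. Its projection to $\mathrm{SL}_2(\mathbb C)$ is dense. Does this projection contain a lattice?

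We answer both questions for a large class of fields. Call a field or a set of primes *stable* if complex conjugation preserves it. Every Galois field and every CM field is stable.

**Theorem 1.1.** *Let $K\subset\mathbb C$ be a stable non-real number field of degree at least $8$. There are infinitely many commensurability classes of closed hyperbolic 3-manifolds with invariant trace field $K$ all of whose traces are algebraic integers. Their systoles are not bounded away from $0$.*

For these fields, this also answers the question of Chesebro and DeBlois [5] on infinitely many classes with one trace field. It comes from the following answer to Question 2, which is the main theorem of the paper.

**Theorem 1.2.** *Let $K\subset\mathbb C$ be a stable non-real number field and $k=K\cap\mathbb R$. Let $B$ be a quaternion algebra over $k$ such that $B\otimes_k\mathbb R\cong M_2(\mathbb R)$ and $A=B\otimes_kK$ is a division algebra. Let $S$ be a stable finite set of primes of $K$ at which $A$ splits. Suppose that, apart from the given embedding, $A$ splits at three or more places that are archimedean or in $S$.*

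*Then every finite index subgroup of the norm one group of an $\mathcal O_{K,S}$-order of $A$ contains torsion-free cocompact lattices $\Gamma$ of $\mathrm{SL}_2(\mathbb C)$ with invariant trace field $K$, invariant quaternion algebra $A$ and set of denominators $S$. The systole of $\mathbb H^3/\Gamma$ can be taken arbitrarily small.*

**Theorem 1.3.** *Let $K$ be a stable non-real number field with $r$ archimedean places, and $S$ a stable finite set of primes with $r+|S|\ge4$. Then the answer to Question 1 is yes, for infinitely many commensurability classes of closed manifolds.*

Our manifolds are doubles along totally geodesic surfaces, so the method does not reach fields that are not stable.

We build the manifolds from hyperideal tetrahedra whose vertices lie in one orbit of $\Lambda$. Faces are paired by elements of $\Lambda$, so the arithmetic is automatically right. The difficulty is to pair all the faces while making the angle around each edge exactly $2\pi$, and not a larger multiple. We work with partial gluings, and show that any partial gluing with many free faces can be extended to one with half as many, all from a fixed finite list. Repeating this produces the same boundary twice, and the region between the two copies closes up.

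Several ideas are borrowed. Matching building blocks by equidistribution, and repairing the mismatch by a homological argument, follows Kahn and Markovic [11], [12]. Filling gaps by chains of nearly tangent circles goes back to Brooks [4]. Shrinking a leftover repeatedly is the theme of iterative absorption in combinatorics [2].

Sections 2 and 3 set up the geometry and the arithmetic. Section 4 gives two ways of shrinking a boundary, and Section 5 proves Theorem 1.2. We deduce the other theorems in Section 6 and add some comments in Section 7. The homological step, Proposition 5.1, is proved in Section 8.

## 2. Background I (Hyperbolic Geometry)

Throughout, $\delta>0$ is a sufficiently small number and $L=\delta^{-2/3}$. We write $c_0,C_0$ for positive constants that do not depend on $\delta$, and $c,C$ for those that may. Their values change from line to line.

**2.1. Hyperideal tetrahedra.** Let $Y=\{y\in\mathbb R^{3,1}:\langle y,y\rangle=1\}$, and let $r_y$ be the reflection of $\mathbb H^3$ in $y^\perp$. An *edge* is a pair $e=\{v,w\}\subset Y$ with $v+w$ future-pointing and $\langle v,w\rangle=-\cosh\ell$ for some $\ell>0$. Its *length* is $\ell$, and its *midpoint* is the point of $\mathbb H^3$ on the ray of $v+w$. The isometry $r_vr_w$ is a translation of length $2\ell$.

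A *triangle* is a triple of vectors that pairwise form edges. For short edges it spans a plane of $\mathbb H^3$, which has two *sides*. Let $S_e$ be the unit circle of the Euclidean plane $e^\perp$. The third vertex $u$ of a triangle containing $e$ projects to a *direction* $\theta_e(u)\in S_e$. It is determined by this direction and the lengths of $\{u,v\}$ and $\{u,w\}$.

Four vectors that form six edges shorter than a small constant $\ell_*$ are the vertices of a hyperideal tetrahedron [7]. This is a compact polyhedron bounded by four hexagons, in the planes of the triangles, and by four truncation faces, in the planes $v^\perp$. Any six such lengths occur, because the Gram matrix $\mathcal G$ is close to the one with diagonal entries $1$ and all others $-1$, which has signature $(3,1)$. The dihedral angle at an edge of length $\ell$ is the angle between the directions of the other two vertices, and satisfies
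$$\sin\theta=\sinh\ell\cdot\sqrt{\frac{-\det\mathcal G}{\det\mathcal G'\,\det\mathcal G''}},$$
where $\mathcal G',\mathcal G''$ are the Gram matrices of the two triangles at that edge. Hence $\theta=\ell f$, with $f$ an analytic function of the squares of the six lengths. If the opposite edge has length $\ell'$ and the other five lengths tend to $0$, then $f\to\cosh(\ell'/2)$. We choose $\ell_*$ so that
$$\tfrac12\le f\le2,\qquad \tfrac19\le\partial f/\partial(\ell'^2)\le\tfrac17. \tag{2.1}$$

**2.2. Cells and bridges.** An edge is *thin* if its length lies in $(\delta,2\delta)$. A *cell* is one of the following.

- A tetrahedron with six thin edges.
- A *wheel*: a cycle of tetrahedra around a common edge, the *hub*, with angle sum $2\pi$ there and with all the other edges thin.

The *faces* of a cell are its triangles that do not contain a hub. Each has an outward side. Being a cell of a given combinatorial type is an open condition on the vertices, since the angle sum at a hub is always a multiple of $2\pi$.

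Let $u,u'$ form triangles with $e=\{v,w\}$. A *bridge* over $e$ from $u$ to $u'$ consists of vectors $u=u_0,\dots,u_j=u'$ whose directions advance from $\theta_e(u)$ to $\theta_e(u')$ along the shorter arc, together with cells $P_1,\dots,P_j$. The cell $P_i$ is either the tetrahedron $\{v,w,u_{i-1},u_i\}$, or a wheel with hub $\{u_{i-1},u_i\}$ that contains this tetrahedron. We require $P_1$ and $P_j$ to be tetrahedra.

**Lemma 2.1.** *Suppose that the five lengths among $v,w,u,u'$ other than that of $\{u,u'\}$ lie in $[\delta,2\delta]$, and that the angle $\Theta$ between $\theta_e(u)$ and $\theta_e(u')$ lies in $[L\delta,30L\delta]$. Then there is a bridge with at most $C_0L$ tetrahedra, whose new edges other than hubs have lengths in $[5\delta/4,7\delta/4]$.*

*Proof.* It suffices to choose the lengths so that the angles at $e$ add up to $\Theta$. Start with tetrahedra only, give all new edges length $3\delta/2$, and use as many as possible with angle sum at most $\Theta$. There are between $L/5$ and $60L$ of them, and they fall short of $\Theta$ by some $s\le4\delta$.

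Let $n_0\le n\le1/\delta$, with $n_0>4\pi/\ell_*$ fixed. By (2.1) and the intermediate value theorem, there is a wheel with $n$ tetrahedra in which $e$ is opposite the hub, the hub has length in $[\pi/n,4\pi/n]$, and all the other edges have length $3\delta/2$. By (2.1) again, putting this wheel in place of some $P_i$ with $1<i<j$ increases the angle at $e$ by an amount between $c_0\delta n^{-2}$ and $C_0\delta n^{-2}$.

Take the least $n\ge n_0$ with $C_0\delta n^{-2}\le s$. This substitution reduces $s$ by a definite fraction and leaves it nonnegative. Repeat until $s\le L\delta^3/200$. Since $(L\delta^2)^{-1/2}=L$ and $s$ decreases geometrically, we use $O(\log L)$ wheels with $O(L)$ tetrahedra in all.

At least $L/10$ of the $P_i$ with $1<i<j$ are still tetrahedra. Lengthening their edges $\{u_{i-1},u_i\}$ to $7\delta/4$ would increase each angle at $e$ by at least $\delta^3/12$. So some intermediate length absorbs $s$ exactly. $\square$

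From now on, all bridges and wheels have at most $C_0L$ tetrahedra, so there are finitely many combinatorial types.

**2.3. Layers.** By Lemma 2.1, compactness and a partition of unity, we can fix the following smooth probability densities. They depend smoothly on their data and are equivariant under all isometries of $\mathbb H^3$. They are supported on compact sets in which the new edges other than hubs are thin.

1. For a thin triangle with a chosen side, a density for an *apex*, which forms a thin tetrahedron with it on that side.
2. For a thin edge $e$ and a *nominal direction* $\theta\in S_e$, a density for a *station* $u$, which forms a thin triangle with $e$. We take it of the form
$$\sigma_e(u)\cdot\frac1{L\delta}\,b\Big(\frac{\theta_e(u)-\theta}{L\delta}\Big), \tag{2.2}$$
where $b\le1$ is an even density on $[-1,1]$, and $\sigma_e$ is invariant under rotation about $e$ and projects to arc length on $S_e$.
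3. For data as in Lemma 2.1, a density on the bridges.

A *cap* on a triangle with a chosen side consists of the tetrahedron to an apex and, over each of the three edges, a bridge from the apex to a station. The nominal direction of the station is between $10L\delta$ and $21L\delta$ beyond the triangle. A *link* over $e$ is a bridge between two stations whose nominal directions are between $10L\delta$ and $20L\delta$ apart.

Suppose that two triangles at $e$ bound an empty wedge, or *gap*, of angle at least $30L\delta$. Caps on the two triangles and a sequence of links fill it exactly. A *layer* consists of caps on a collection of triangles, together with links filling the gaps at all their edges. The vertices of these triangles are *old*, and the others are *new*. Two facts are immediate.

- Each outer face of a layer contains at most one old vertex.
- Each edge of an outer face lies in at most four tetrahedra, so the angle there is at most $16\delta$.

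## 3. Background II (Number Theory)

**3.1. The arithmetic group.** We keep the notation of Theorem 1.2. Let $x\mapsto x^*$ be the involution of $A$ that is the standard involution on $B$ and complex conjugation on $K$. The reduced norm on the 4-dimensional $k$-space $\{x=x^*\}$ has signature $(3,1)$ over $\mathbb R$. The norm one group $A^1$ acts on this space by $x\mapsto\gamma x\gamma^*$. The stabilizer of $v_0=1$ is $B^1$, and conjugation by $r_{v_0}$ acts on $A^1$ as complex conjugation.

Let $G=G_0\times G'$ be the product of the groups $A^1_{\mathfrak p}$ over the archimedean places and the places in $S$, where $G_0=\mathrm{SL}_2(\mathbb C)$ belongs to the given embedding. Fix three noncompact factors $G_1,G_2,G_3$ of $G'$. Let $\Lambda$ be a torsion-free $S$-congruence subgroup of $A^1$ that is invariant under complex conjugation. It is a cocompact lattice in $G$, and by strong approximation $\Lambda G_j$ is dense in $G$ for every noncompact factor $G_j$ [15]. It suffices to prove Theorem 1.2 for $\Lambda$, since the three invariants do not change on passing to finite index.

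Put $V=\Lambda v_0$, regarded as a subset of both $Y$ and $Y'=G'v_0$. The reflections $r_v$, $v\in V$, lie in $\Lambda\rtimes\langle r_{v_0}\rangle$. This group acts properly on $\mathbb H^3\times X$, where $X$ is the product of the symmetric spaces and trees of $G'$, a CAT(0) space with base point $z_0$. For $z\in X$, let $\|v\|_z$ be the distance from $z$ to the fixed set of $r_v$. It is a convex function of $z$.

**Lemma 3.1.** *(1) For each neighborhood $U$ of $1$ in $G_0$ there is $C$ such that, for all $y\in Y$, $z\in X$ and $g\in G_0$ with $gv_0=y$, some $u\in V\cap gUv_0$ has $\|u\|_z\le C$.*

*(2) There is a thin tetrahedron $\{v_0,u_1,u_2,u_3\}\subset V$ such that the numbers $4\langle v_0,u_i\rangle^2$, $i=1,2$, generate $k$, and at each prime of $S$ one of them is not integral.*

*Proof.* (1) By density and cocompactness, $G=\Lambda\cdot(U^{-1}\times\Omega')$ for some compact $\Omega'\subset G'$.

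(2) Two of $G_1,G_2,G_3$ lie over different places $\mathfrak q_1,\mathfrak q_2$ of $k$. By strong approximation, we can approximate any thin tetrahedron in $Y$ while imposing open conditions on $u_i$ at all the other places of $k$ that occur in $G'$, except $\mathfrak q_i$. The function $\langle v_0,\cdot\rangle$ is unbounded on the orbit of $v_0$ at a noncompact place, and takes the value $0$ at a compact one. So we may ask that $2\langle v_0,u_i\rangle$ be non-integral at the finite places, and that $|\langle v_0,u_i\rangle|\notin[1,2]$ at the archimedean ones. At the given embedding this absolute value lies in $[1,2]$. Hence no other embedding of $k$ fixes both numbers. $\square$

We call the tetrahedron in (2) the *seed*.

**3.2. Complexes.** Elements of $G'$ will be called *frames*. Fix a bounded Borel fundamental domain $\mathcal D$ for $\Lambda$ on $\mathbb H^3\times G'$. Fix also a compact symmetric neighborhood $\Omega$ of $1$ in $G'$, a product of neighborhoods in the factors, containing the projection of $\mathcal D$. These choices do not depend on $\delta$. A *jitter* of a frame $h$ is a uniformly random point of $h\Omega$.

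An edge $e\subset V$ and a frame $h$ determine a *marker* $\lambda(e,h)\in\Lambda$ by the condition
$$(\text{midpoint of }e,\ h)\in\lambda(e,h)\,\mathcal D.$$
Viewed in $G'$, the marker lies in $h\Omega$. A *figure* is a thin edge, a thin triangle, a cell, a cap or a link. From now on, figures have their vertices in $V$ and carry a marker on each thin edge. The group $\Lambda$ acts freely on figures, and the *type* of a figure is its orbit. An *oriented type* $\tau$ is the type of a triangle with a chosen side, and $\bar\tau$ has the other side.

A *complex* $W$ is a finite collection of cells in which some faces of opposite oriented types are paired, so that each closed cycle of cells around an edge has total angle $2\pi$. Unpaired faces are *free*. A maximal chain of cells around an edge that is not closed is a *fan*. After translating its marked edge to a fixed representative $e$ of its type, a fan occupies an arc of $S_e$. We call $W$ *admissible* if every fan has angle at most $16\delta$. Every fan has angle at least $\delta/2$.

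Let $|W|$ be the number of free faces, let $n_W(\tau)$ be the number of oriented type $\tau$ with respect to the outward side, and put
$$\partial W(\tau)=n_W(\tau)-n_W(\bar\tau).$$
Then $\partial W$ is the sum of the $\partial P$ over the cells $P$ of $W$. We write $\|\cdot\|$ for the $\ell^1$ norm of a function on types.

**Lemma 3.2.** *Suppose that a complex has no free faces and contains the seed. Then $\Lambda$ contains a torsion-free cocompact lattice of $G_0$ with invariants $K,A,S$ and a closed geodesic of length less than $4\delta$.*

*Proof.* The component of the seed is a compact oriented hyperbolic manifold with totally geodesic boundary. Its holonomy lies in $\Lambda$, and its boundary lifts to planes $v^\perp$ with $v\in V$. So the holonomy $\Gamma$ of its double lies in the orientation-preserving part of $\Lambda\rtimes\langle r_{v_0}\rangle$, which is $\Lambda$.

The group $\Gamma$ contains $r_{v_0}r_{u_i}$, which has squared trace $4\langle v_0,u_i\rangle^2$ and length less than $4\delta$. Thus the invariant trace field contains $k$. It lies in $K$ and is not real [13], so it equals $K$, and the invariant quaternion algebra is then $A$. The denominators are exactly $S$ by Lemma 3.1(2). $\square$

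A triangle has *height* at most $H$ if there is a *center* $z\in X$ with $\|v\|_z\le H$ for its three vertices and $d(z,\lambda z_0)\le H$ for its three markers.

**Lemma 3.3.** *There are finitely many types of triangles of height at most $H$.*

*Proof.* Translate one marker to $1$. The vertices then lie in a compact subset of $Y$. The markers and the reflections in the vertices move a fixed point of $\mathbb H^3\times X$ a bounded distance. $\square$

**3.3. Counting.** The analytic input is property $(\tau)$ [6].

**Theorem 3.4.** *For $j=1,2,3$, the representation of $G_j$ on the functions of mean zero in $L^2(\Lambda\backslash G)$ has no almost invariant vectors.*

Let $\beta_j$ be a symmetric probability measure on $G_j$ with a smooth compactly supported density, positive on a generating neighborhood of $1$. (At a finite place, smooth means locally constant.) Let $\chi\ge0$ be a smooth compactly supported function on $Y'$. In Section 8 we will ask that $\chi$ be positive on a certain compact set. For a large integer $R$, put
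$$\omega_j(y)=\int\chi(x^{-1}y)\,d\beta_j^{*R}(x)\qquad(y\in Y').$$
If $\omega_j(h^{-1}v)>0$, then $\|v\|_{hz_0}\le CR$. The constants $c,C$ never depend on $R$, and we write $\varepsilon=e^{-cR}$.

**Lemma 3.5.** *After rescaling $\chi$, the following holds for Lipschitz functions $\varphi$ supported in a fixed compact subset of $Y$, uniformly in $(g,h)\in G_0\times G'$:*
$$\sum_{v\in V}\varphi(g^{-1}v)\,\omega_j(h^{-1}v)=\int_Y\varphi+O\big(\varepsilon\|\varphi\|_{\rm Lip}\big).$$

*Proof.* The function $\psi(g,h)=\sum_v\varphi(g^{-1}v)\chi(h^{-1}v)$ lives on the compact space $\Lambda\backslash G$. The stabilizer of $v_0$ in $\Lambda$ is a cocompact lattice in its stabilizer in $G$. So by unfolding, the mean of $\psi$ is a constant times $\int\varphi\int\chi$, and we rescale to make it $\int\varphi$.

The left side of the lemma is $\mathcal A^R\psi$, where $\mathcal A$ is right averaging by $\beta_j$. By Theorem 3.4 it converges to the mean exponentially in $L^2$. It is invariant under a fixed compact open subgroup at the finite places, and has Lipschitz constant $O(\|\varphi\|_{\rm Lip})$ at the archimedean ones. For $G_j$ this holds because $\beta_j$ has a smooth density, and for the other factors because they commute with $\mathcal A$. Hence it also converges uniformly, with a smaller exponent. $\square$

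To *sample* new vertices $u_i$ from a smooth density $\kappa$ at frames $h_i$ means to choose them in $V$ with probability proportional to $\kappa(u)\prod\omega_1(h_i^{-1}u_i)$. By Lemma 3.5 the normalizing constant is $1+O(\varepsilon)$. When we sample a layer, we choose apexes and stations first, and bridges afterwards. Each new thin edge is marked using the frame of one of its new endpoints, by a fixed rule.

**3.4. Models.** Fix a combinatorial type of figure, with vertices indexed by $i$ and thin edges indexed by $e$. Choose the following data.

- A Lipschitz function $F\ge0$ of the vertices in $Y$, invariant under all isometries of $\mathbb H^3$, compactly supported modulo them, and vanishing unless the vertices form such a figure.
- A finite compactly supported measure $\pi$ on tuples of frames $y=(y_i,y_e)$.
- Indices $j_i\in\{1,2,3\}$.

They define a function on types,
$$\nu(v,\lambda)=F(v)\int_{G'}\!\int\prod_i\omega_{j_i}\big((gy_i)^{-1}v_i\big)\prod_e\mathbf 1\big[\lambda_e=\lambda(e,gy_e)\big]\,d\pi(y)\,dg. \tag{3.1}$$
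A *model* is a finite sum of such functions. Its *roughness* $\rho$ is the sum of the numbers $\|F\|_{\rm Lip}\,|\pi|$, the norm being taken on figures in a fixed compact set of positions. Its *radius* is the largest distance by which the $y_i$ and $y_e$ move $z_0$. A triangle in the support of a model of radius $H$ has height at most $H+CR$. We regard a triangle model as a function on oriented types that takes the same value on $\tau$ and $\bar\tau$.

**Lemma 3.6.** *Let $\nu$ be a model of roughness $\rho$.*

1. *$\|\nu\|\le C\rho$.*
2. *The marginal of $\nu$ on a thin edge or triangle of the figure is within $C\varepsilon\rho$ of the model obtained by integrating $F$ over the other vertices and projecting $\pi$.*
3. *The marginal on a face of a cell, with its outward side, is within $C\varepsilon\rho$ of a triangle model of roughness at most $C\rho$. Consequently $\|\partial\nu\|\le C\varepsilon\rho$, where $\partial$ is summed over the cells of the figure.*

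*Proof.* (1) Bound $F$ by $C\|F\|_{\rm Lip}\int_{G_0}F_1(g^{-1}v)\,dg$, with $F_1$ a fixed compactly supported Lipschitz function. The sum over types then unfolds to an integral over $\Lambda\backslash G$ of sums that are bounded by Lemma 3.5.

(2) Summing over the marker of an omitted edge gives $1$. Sum over the omitted vertices one at a time, using Lemma 3.5. The error is at most $C\varepsilon\|F\|_{\rm Lip}$ times the double integral in (3.1) for the remaining figure, on a compact set of shapes. Now use (1).

(3) The same computation applies, with $F$ integrated over the figures that make a given side outward. Reflection in the plane of the face preserves $F$ and exchanges the sides, so the two integrals are equal. The double integral does not depend on the side. $\square$

## 4. Shrinking the boundary

We write $W\subset W'$ if $W'$ is obtained from $W$ by adding cells and pairings.

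**4.1. The height.** The first operation lowers the height, at a bounded cost.

**Proposition 4.1.** *There is $H_0$ with the following property. If the free faces of an admissible complex $W$ have height at most $H$, then one layer gives an admissible $W'\supset W$ with $|W'|\le C|W|$, whose free faces have height at most $\max(H_0,3H/4)$.*

*Proof.* Close each fan by itself, filling a gap of angle at least $2\pi-16\delta$. As $\delta$ is small, each gap has more than $100$ links. Choose such a layer in $Y$, within the supports of our densities.

Assign a point $z_u\in X$ to each new vertex $u$. Vertices of a cap get the center of its triangle. The centers $z,z'$ at the two ends of a gap over $\{v,w\}$ are within $2H$ of each other, since both are near the marker. Space the points of the stations evenly along $[z,z']$, and give the inner vertices of a link the point of its first station. Points in one cell then differ by at most $H/50$, and by convexity $\|v\|_{z_u},\|w\|_{z_u}\le H$.

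By Lemma 3.1(1) we can move each $u$ slightly so that $u\in V$ and $\|u\|_{z_u}\le C$. Mark an edge between new vertices by a frame taking $z_0$ near the point of an endpoint. For an edge $\{v,u\}$ with $v$ old, use instead the point $z'_u$ halfway from $z_u$ to the fixed set of $r_v$.

An outer face has at most one old vertex. Take $z'_u$ as its center if it has one, and $z_u$ otherwise. Its height is then at most $H/2+H/50+C$. $\square$

We enlarge $H_0$ so that it also bounds the heights of the faces of the seed, with some fixed markers.

**4.2. The number of faces.** We need a packing lemma.

**Lemma 4.2.** *Consider half-open arcs of length at most $\eta<1$ in a circle of length $2\pi$, with endpoints in a finite set $Z$, covering each point at most $w$ times. They can be divided into at most $w/(1-\eta/2\pi)+|Z|+7/\eta$ families of pairwise disjoint arcs.*

*Proof.* Add at most $7/\eta$ points to $Z$ so that consecutive points are within $\eta$. Add arcs between consecutive points until the circle is covered exactly $\lfloor w\rfloor$ times. Now each point starts as many arcs as it ends, so the arcs form closed Euler tours, at most one for each point. Cut each tour greedily into runs of length at most $2\pi$. Every run but the last is longer than $2\pi-\eta$. $\square$

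For a complex $W$ and a triangle model $m$, define the *defect*
$$D(W,m)=\|(n_W-m)^+\|+\|\partial W\|.$$
Then $|W|\le\|m\|+D(W,m)$. Below, $o(N)$ refers to $N\to\infty$ with $R$ and $H$ fixed, and is uniform in $W$ and $m$. Only finitely many types occur in this limit, so a bounded error for each type is $o(N)$. We use repeatedly that a sum of $O(N)$ bounded random variables, each dependent on boundedly many others, has variance $O(N)$.

**Proposition 4.3.** *Let $\delta$ be small and $R$ large. Let $W$ be admissible and let $m$ be a triangle model of roughness $\rho$, with $|W|$ and $\rho$ both $O(N)$. Suppose that $H$ bounds the heights of the free faces and the radius of $m$. Then there are an admissible $W'\supset W$ and a triangle model $m'$, with heights and radius at most $H+CR$, such that*
$$\rho'\le C\rho,\qquad\|m'\|\le\tfrac12\|m\|+C\varepsilon\rho,\qquad D(W',m')\le C\big(D(W,m)+\varepsilon\rho\big)+o(N).$$

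*Proof.* Write $D=D(W,m)$. Sum the three edge marginals of $m$, and let $\hat m$ be the edge model that approximates the result, by Lemma 3.6. Thus $\|\hat m\|\le3\|m\|+C\varepsilon\rho$. For an edge type $e$, let $D_e$ be the error of this approximation at $e$, plus the sum of $(n_W-m)^++|\partial W|$ over the triangles at $e$. Then $\sum D_e\le3D+C\varepsilon\rho$.

Let $w_e(\theta)$ be the number of fans of type $e$ covering $\theta\in S_e$, and let $w_e$ be its maximum. The jumps of $w_e(\theta)$ are sums of values of $\pm\partial W$, so its oscillation is at most $D_e$. There are at most $(\hat m(e)+D_e)/2$ fans, each of angle at most $16\delta$. Hence
$$w_e(\theta)\ge w_e-D_e,\qquad w_e\le2\delta\,\hat m(e)+2D_e. \tag{4.1}$$

**Step 1. Pairing most of the faces.** Match free faces of opposite types, leaving at most $|\partial W(\tau)|$ of each type unmatched. This strings the fans into paths and cycles. The angle of a cycle is a multiple of $2\pi$, so a cycle contains at least $\pi/(8\delta)$ fans.

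Put $p=\delta^{5/6}$ and $Q=\lceil\delta^{-6/7}\rceil$. Discard each matched pair independently with probability $p$. Then discard also every pair lying in a run of $Q$ consecutive surviving pairs around some edge. A pair has three edges, so it is discarded with probability at most $p+3Q(1-p)^{Q/3}\le2p$.

Glue the remaining pairs. No cycle closes, and the new fans have angle at most $20\delta^{1/7}$. For some outcome, the number of free faces of each type is
$$n_1(\tau)\le2p\,n_W(\tau)+|\partial W(\tau)|+o(N). \tag{4.2}$$
The functions $w_e(\theta)$ have not changed.

**Step 2. Grouping the fans.** Extend the arc of each new fan forward by $30L\delta$. At most $62Lw_e$ of the original fans end in a given interval of that length, since each has angle at least $\delta/2$. By (4.2), the extended arcs cover each point at most $(1+124pL)w_e+D_e+o(N)$ times. Here $pL=\delta^{1/6}$.

Lemma 4.2 divides the fans of type $e$ into at most $(1+C_0\delta^{1/7})w_e+2D_e+o(N)$ families. Within a family the fans are separated by gaps of angle at least $30L\delta$. Each family covers each direction once, by a fan or by a gap. By (4.1), the number of gaps covering any one direction is at most
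$$g_e=C_0\delta^{8/7}\hat m(e)+C_0D_e+o(N). \tag{4.3}$$

**Step 3. Filling the gaps.** Sample a layer with a cap on every free face and links in all these gaps. Each family becomes a closed cycle of angle $2\pi$. Put the nominal directions of the stations of a cap exactly $10L\delta$ beyond its triangle. Use the following independent frames.

- For each station over $e$, a jitter of the marker of $e$.
- For all the inner vertices of a link over $e$, one such jitter.
- For all the remaining vertices of a cap, one jitter of a randomly chosen marker of its triangle.

We compare the result with two models. In (3.1), the marker of $e$ lies in $gy_e\Omega$. So the law of its jitter is at most $C_0$ times the uniform law on $gy_e\Omega^2$. A cap or link uses at most four jitters.

Define $\nu_{\rm cap}$ from $m$ by multiplying $F$ by the densities of Section 2.3, and extending $\pi$ by new frames uniform in $y_e\Omega^2$. By Lemma 3.6(2), $\|\nu_{\rm cap}\|\le\|m\|+C\varepsilon\rho$. By (4.2), the expected number of caps of each type is at most $C_0p\,\nu_{\rm cap}$, up to an error of norm $CD+o(N)$.

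Define $\nu_{\rm link}$ from $\hat m$ in the same way. This time multiply $F$ by $\sigma_e(u)\sigma_e(u')$, by the density of the bridge, and by a smooth cutoff in the angle between $u$ and $u'$ that equals $1$ on $[8L\delta,22L\delta]$ and is supported in $[L\delta,30L\delta]$. Then
$$\|\nu_{\rm link}\|\le C_0L\delta\,\|m\|+C\varepsilon\rho.$$
Links whose first nominal direction is within $L\delta$ of $\theta_e(u)$ lie in distinct gaps covering $\theta_e(u)$. There are therefore at most $g_e$ of them. By (2.2) and (4.3), the expected number of links of each type is at most $C_0\delta^{8/7}(L\delta)^{-2}\nu_{\rm link}$, up to an error of norm $C(D+\varepsilon\rho)+o(N)$.

Let $\nu$ be the sum of these two bounds, and let $a$ count the caps and links actually used, by type. Then $\nu$ has roughness at most $C\rho$, and for some outcome
$$\|\nu\|\le C_0\delta^{1/7}L^{-1}\|m\|+C\varepsilon\rho,\qquad\|(a-\nu)^+\|\le C(D+\varepsilon\rho)+o(N). \tag{4.4}$$

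**Step 4. Restoring the balance.** For each type of cap or link, add $\lceil(\nu-a)^+\rceil$ copies of its cells, glued to nothing. Call the result $W'$. It is admissible. The count of all the added caps and links differs from $\nu$ by at most the second bound in (4.4). By Lemma 3.6(3),
$$\|\partial W'\|\le\|\partial W\|+\|\partial\nu\|+C(D+\varepsilon\rho)+o(N)\le C(D+\varepsilon\rho)+o(N).$$

Let $m'$ be the sum of the triangle models that Lemma 3.6(3) gives for all the faces of all the cells of $\nu$. Every free face of $W'$ is a face of an added cell, so $\|(n_{W'}-m')^+\|$ satisfies the same bound. A cap or link has at most $C_0L$ faces, so
$$\|m'\|\le C_0\delta^{1/7}\|m\|+C\varepsilon\rho.$$
Since $C_0$ does not depend on $\delta$, we can make $C_0\delta^{1/7}\le\frac12$.

The radius has grown by at most $C$. For an outer face of the layer, the center of the triangle under its cap, or at an end of its gap, shows that the height is at most $H+CR$. $\square$

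## 5. How to close up? (Theorem 1.2)

Proposition 4.3 is useful only when the defect is very small. The next statement provides a starting point. Its proof is postponed to Section 8.

**Proposition 5.1.** *For a suitable $\chi$ and all large $R$, the following holds. Let $W$ be admissible with $|W|=N$ and free faces of height at most $H_0$. One can close each fan of $W$ by itself with a layer, and add unglued cells, to get an admissible $W'$ and a triangle model $m$ with*
$$\rho\le CN,\qquad D(W',m)\le C\varepsilon N+o(N),$$
*and with heights and radius at most $CR$.*

**Proposition 5.2.** *There is $N_0$ such that every admissible $W$ with $|W|\ge N_0$ and free faces of height at most $H_0$ lies in an admissible $W''$ with $|W''|\le|W|/2$ and free faces of height at most $H_0$. Moreover, the first step from $W$ to $W''$ is a layer that closes each fan by itself.*

*Proof.* Let $N=|W|$. Apply Proposition 5.1 once and Proposition 4.3 $t$ times. The resulting complex has at most
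$$\big(C2^{-t}+C^{t+1}\varepsilon\big)N+o(N)$$
free faces, of height at most $C(t+1)R$.

Now apply Proposition 4.1 until the height is at most $H_0$. This takes $O(\log((t+1)R))$ steps. It multiplies the number of faces by at most $(C(t+1)R)^a$, where $a$ does not depend on $R$ or $t$.

Take $t=\lceil3a\log_2R\rceil$. For large $R$ the last factor is at most $R^{2a}$, while $2^{-t}\le R^{-3a}$ and $C^{t+1}\varepsilon\le R^Ce^{-cR}$. So we can fix $R$ such that the final count is at most $N/4+o(N)$. $\square$

*Proof of Theorem 1.2.* Assume $N_0\ge4$, and let $W_0$ consist of $N_0$ copies of the seed. Given $W_i$, apply Proposition 5.2 and add unglued copies of the seed. Add at least one, and as few as possible to have at least $N_0$ free faces. This gives admissible complexes $W_0\subset W_1\subset\cdots$ with $N_0\le|W_i|\le4N_0$ and free faces of height at most $H_0$.

The *boundary data* of $W_i$ are the oriented types of its free faces, together with the pairing of their edges by the fans. These data determine the angles of the fans. By Lemma 3.3 there are finitely many possibilities, so $W_i$ and $W_j$ have isomorphic boundary data for some $i<j$.

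Remove the cells of $W_i$ from $W_j$. This exposes one face of a cap for each free face of $W_i$. Pair it with the corresponding free face of $W_j$. All the edges of $W_i$ were closed by the next layer, so the free faces and fans of $W_j$ involve no removed cell. A cycle that passed through $W_i$ consisted of one fan of $W_i$ and one filled gap. That fan has now been replaced by a fan of $W_j$ with the same angle.

We have obtained a complex with no free faces that contains a seed. Lemma 3.2 applies, and $\delta$ can be as small as we like. $\square$

## 6. Examples

*Proof of Theorems 1.1 and 1.3.* Let $B$ be the quaternion algebra over $k$ ramified exactly at two primes that split in $K$ and do not lie under $S$. Then $A$ is a division algebra, and it splits at all the archimedean places and at $S$. If $r+|S|\ge4$, Theorem 1.2 applies. A field of degree at least $8$ has $r\ge4$, so $S$ may then be empty.

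The manifolds are not arithmetic, because $A$ splits at a second archimedean place or some trace is not integral [13]. By Margulis's theorem, a non-arithmetic commensurability class covers a single orbifold, so its systoles are bounded below. Hence infinitely many classes occur. $\square$

For instance, let $K=\mathbb Q(e^{2\pi i/16})$, and let $B$ be ramified at two primes above $17$. Then $\Lambda$ is an irreducible cocompact lattice in $\mathrm{SL}_2(\mathbb C)^4$. Each of its finite index subgroups contains closed hyperbolic 3-manifold groups, in infinitely many commensurability classes.

**Corollary 6.1.** *Every number field is contained in the invariant trace field of a closed hyperbolic 3-manifold with integral traces.*

*Proof.* Adjoin $e^{2\pi i/16}$, take the Galois closure, and apply Theorem 1.1. $\square$

## 7. Final Comments

(1) By Jeon's theorem [10], only finitely many of the manifolds in Theorem 1.1 have volume below a given bound. Theorem 1.1 shows that fixing the field and requiring integral traces does not make the volume bound unnecessary, even up to commensurability. It does not give a lower bound on the systole either.

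(2) When $S$ is empty, our manifolds immerse in the locally symmetric space of $\Lambda$, transversely to the foliation defined by the projection to $\mathbb H^3$. This is the construction proposed in [14, Section 3].

(3) The three noncompact factors are needed only in Section 8. Among stable fields, the ones for which integral traces are provided neither by Theorem 1.3 nor by arithmetic manifolds are the totally complex fields of degrees $4$ and $6$. To treat fields that are not stable, one would have to let cycles close up with a twist about their edge. We have not done this, but we expect the following.

**Conjecture 1.** *The answer to Question 2 is yes for every irreducible lattice.*

## 8. Proof of Proposition 5.1

A layer on $W$ has an unbalanced boundary. We will cancel its expected boundary by adding cells drawn from a model. The obstacle is that the old vertices are few and fixed, while the vertices in a model are equidistributed. We get around it by using frames far from the old vertices.

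**8.1. The layer.** By Lemma 3.3, the vectors $\partial W$ in question span a finite-dimensional space. Each is a sum of boundaries of cells. So there is a finite set $\mathcal C$ of cells, independent of $W$ and $R$, such that
$$\partial W=\sum_{P\in\mathcal C}a_P\,\partial P,\qquad a_P\in\mathbb R,\quad|a_P|\le CN. \tag{8.1}$$
Consider the finitely many triangle types that have height at most $H_0$ or are faces of cells in $\mathcal C$. For each of their edge types $e$, fix a grid in $S_e$ with constant spacing between $10L\delta$ and $11L\delta$. Links will join consecutive grid points. A station of a cap will be at the first grid point that is at least $10L\delta$ beyond its triangle.

A *far point in $G_j$ based at a marker* is the $G_j$-component of a jitter of that marker, multiplied on the right by an independent element with law $\beta_j^{*R}$. Choose one marker for each unoriented triangle type and one for each cell of $\mathcal C$. We sample the layer as follows.

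- Each gap over $e$ gets a far point $\xi_e\in G_3$ based at the marker of $e$. It is the $G_3$-component of the frame of every new vertex over $e$ other than an apex.
- Each cap gets a far point in $G_1$ based at the chosen marker of its triangle. It is the $G_1$-component of the frames of the apex and of the inner vertices of the three bridges.
- All the other components come from independent jitters. These are of the chosen marker of the triangle for an apex, and of the marker of $e$ for any other new vertex over $e$.

Let $\mathrm{Cap}(\tau)$ and $\mathrm{Link}(e,i)$ be the expected contributions to $\partial$ of the outer faces of a cap on $\tau$ and of the $i$-th link over $e$. They depend only on $\tau$ and on $(e,i)$. The expected value of $\partial$ after adding the layer is
$$T(W)=\sum_\tau n_W(\tau)\,\mathrm{Cap}(\tau)+\sum_{e,i}n_W(e,i)\,\mathrm{Link}(e,i),$$
where $n_W(e,i)$ counts the links used. The same formula defines $T$ for three simpler objects:

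- a cell $P\in\mathcal C$;
- a *flat triangle*, which gets a cap on each side and a gap of angle $2\pi$ at each edge;
- a bare edge, which gets a full ring of links.

In all these cases, $n(e,i)-n(e,i-1)$ is the same linear function of the numbers $n(\tau)$. It counts, with signs, the caps that have a station at the $i$-th grid point. By (8.1), $n_W-\sum a_Pn_P$ is symmetric under $\tau\mapsto\bar\tau$, so it is a combination of flat triangles. After subtracting these as well, the numbers $n(e,i)$ do not depend on $i$. Hence $T(W)$ is a combination of the values of $T$ on the three kinds of objects, with coefficients $O(N)$.

We make one more reduction. For a face $\tau$ of $P$, let $\mathrm{Cap}_P(\tau)$ be defined like $\mathrm{Cap}(\tau)$, but with a far point in $G_2$ based at the chosen marker of $P$, in place of the far point in $G_1$. A *test complex* is one of the following objects together with its random layer.

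(a) A cell $P\in\mathcal C$ with caps of the second kind, all sharing one far point in $G_2$.

(b) A flat triangle with two caps of the first kind, sharing one far point in $G_1$.

(c) A flat triangle with a cap of the second kind on the side $\tau$ and one of the first kind on the other side.

(d) A bare edge.

Sharing a far point does not change expected values. The expected boundaries of (b) and (c) differ by $\mathrm{Cap}(\tau)-\mathrm{Cap}_P(\tau)$. Therefore:

**Lemma 8.1.** *$T(W)$ is a combination, with coefficients $O(N)$, of the expected boundaries of finitely many test complexes. Each test complex uses at most one far point in $G_1$ and at most one in $G_2$.*

**8.2. Replacing the old vertices.** Let $\mathcal K$ be a test complex, in a fixed position, with old vertices $v_1,\dots,v_s$. Fix neighborhoods of the $v_i$ in $Y$, so small that moving the $v_i$ within them keeps all the cells in a compact set of cells. From fixed smooth densities on these neighborhoods, sample the following vertices.

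- A vertex $u_i$ near $v_i$, for each $i$.
- A vertex $u_{il}$ near $v_l$, for each $l\ne i$. Its frame has the far points of $\mathcal K$ in $G_1$ and $G_2$ as components, where these exist. If $e=\{v_i,v_l\}$ is thin, its frame also has the component $\xi_e$.

All the other components of these frames come from independent jitters of a fixed marker of $\mathcal K$.

Let $\mathcal K_0$ be obtained from $\mathcal K$ by replacing every $v_l$ by $u_l$. Let $\mathcal K_i$ be obtained by keeping $v_i$ and replacing the other $v_l$ by $u_{il}$. Let $\mathcal K_i'$ be $\mathcal K_i$ with $v_i$ replaced by $u_i$. An edge with a new endpoint in $\mathcal K$ is marked using the same frame as in $\mathcal K$. Any other thin edge uses the frame of an endpoint, which in $\mathcal K_i$ and $\mathcal K'_i$ is one of the $u_{il}$.

Each outer face of $\mathcal K$ contains at most one old vertex. Comparing faces gives
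$$\partial\mathcal K=\partial\mathcal K_0+\sum_i(\partial\mathcal K_i-\partial\mathcal K_i'). \tag{8.2}$$

In a cell of $\mathcal K_i$ containing $v_i$, the frames of all the other vertices and of all the thin edges share a far point in some $G_j$.

- For the cell $P$ in (a), it is the far point in $G_2$.
- For the tetrahedron to an apex, and for the first cell of a bridge from an apex, it is the far point of the cap.
- For any other cell over an edge $e$, it is $\xi_e$.

**Lemma 8.2.** *For a suitable $\chi$, the law of the type of each cell of $\mathcal K_0$, $\mathcal K_i$ and $\mathcal K_i'$ is bounded above by a model of roughness at most $C$ and radius at most $CR$.*

*Proof.* We treat a cell containing $v_i$, whose frames share a far point in $G_j$. Fix all the frames, and sum over the sampled vertices outside the cell using Lemma 3.5. The probability of obtaining a given cell $P$ is then at most $C\Phi(P;h)$. Here $\Phi$ is the product of the factors $\omega_1(h_u^{-1}u)$ over the sampled vertices of $P$, times the indicator functions of its markers. The probability vanishes unless the vertices of $P$ lie in a fixed compact set $\mathcal P$ of positions in $Y$.

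Next consider the law of the frames. Each component has the form $bt$ or $btx$, where $b$ comes from a fixed finite list of markers, $t$ is uniform in a factor of $\Omega$, and $x$ is a random walk. Components are independent unless they are equal. Choose a compact product neighborhood $U$ of $1$ with $b^{-1}U^{-1}b\subset\Omega$ for all these $b$.

Let $\pi$ be the law of the components outside $G_j$, with $\Omega^2$ in place of $\Omega$, and with the $G_j$-components set to $1$. For each $g\in U$, the true law of the components outside $G_j$ is at most $C$ times the left translate of $\pi$ by $g$. The common $G_j$-component is $btx$. So the law of the frames is at most $C$ times the law of $gxy$, where $g$ is uniform in a fixed compact set $\mathcal Q\subset G'$, $x$ has law $\beta_j^{*R}$, and $y$ has law $\pi$.

The sets $\mathcal Q$ do not depend on $\chi$ or $R$. We choose $\chi$ to be positive on the finitely many compact sets $\mathcal Q^{-1}v_i$.

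Let $v$ be the vertex of $P$ in the place of $v_i$. The probability of the type of $P$ is at most
$$C\sum_\lambda\int_{\mathcal Q}\iint\Phi(\lambda P;gxy)\,d\pi(y)\,d\beta_j^{*R}(x)\,dg,$$
where the sum is over the $\lambda\in\Lambda$ with $\lambda P\in\mathcal P$ and $\lambda v=v_i$. Substitute $h=\lambda^{-1}gx$. For fixed $h$ and $x$, the conditions $\lambda P\in\mathcal P$ and $\lambda hx^{-1}\in\mathcal Q$ leave boundedly many $\lambda$, because $\Lambda$ is discrete in $G$. If one of these has $\lambda v=v_i$, then $xh^{-1}v\in\mathcal Q^{-1}v_i$, and so $\chi(xh^{-1}v)\ge c$. Since $\beta_j$ is symmetric, the probability is at most
$$C\,F(P)\int_{G'}\!\int\omega_j(h^{-1}v)\,\Phi(P;hy)\,d\pi(y)\,dh,$$
where $F$ is a fixed invariant Lipschitz function that is at least $1$ on $\mathcal P$ and is supported on cells. This has the form (3.1), with radius at most $CR$.

For a cell with no old vertex, the same argument applies without singling out a factor $G_j$, and without $x$ and $\omega_j$. $\square$

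**8.3. Completion of the proof.** Let $\nu$ be the sum of the models given by Lemma 8.2, over all the cells and all the test complexes. Its roughness is at most $C$. By Lemma 8.1 and (8.2), there are a real function $\mu$ on cell types and a constant $C_1$ with
$$\partial\mu=T(W),\qquad|\mu|\le C_1N\nu.$$

Add the random layer to $W$, choosing an outcome in which the number of outer faces of each oriented type is within $o(N)$ of its expectation. Then add $\lceil C_1N\nu-\mu\rceil$ unglued cells of each type. The resulting complex $W'$ is admissible, and by Lemma 3.6(3),
$$\|\partial W'\|\le\|T(W)+C_1N\,\partial\nu-\partial\mu\|+o(N)\le C\varepsilon N+o(N).$$

An outer face of a cap or link has the same law as an outer face of a test complex of kind (b) or (d). That face is a face of a cell of $\mathcal K_0$ or of some $\mathcal K_i$. So all the free faces of $W'$ are bounded by $CN$ times the face marginals of $\nu$, up to $o(N)$. Let $m$ be $CN$ times the sum of the corresponding triangle models. Then $\rho\le CN$ and $\|(n_{W'}-m)^+\|\le C\varepsilon N+o(N)$, and the heights and the radius are at most $CR$. This proves Proposition 5.1. $\square$
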